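# A sharp threshold for computing permanents of complex matrices near the all-ones matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A=(a_{ij})$ be an $n\times n$ complex matrix with $|a_{ij}-1|\le\gamma$ for all $i,j$. For every fixed $\gamma<1/\sqrt2$, we approximate the permanent of $A$ within relative error $\epsilon$ deterministically, in time polynomial in $n$ and $1/\epsilon$. For every fixed $\gamma>1/\sqrt2$, the problem is #P-hard. The best previous algorithm was quasi-polynomial and required $\gamma<1/2$. We also show that $1/\sqrt2$ is the threshold for the permanent to have no zeros for all large $n$. The algorithm and the zero-free region extend to hafnians.

## 1. Introduction and main results

For an $n\times n$ complex matrix $A=(a_{ij})$, we write
$$\operatorname{per}A=\sum_{\sigma\in S_n}\prod_{i=1}^n a_{i\sigma(i)}$$
for its *permanent*. Exact evaluation is #P-hard even for 0-1 matrices [Va79]. Non-negative matrices admit a fully polynomial randomized approximation scheme [J+04], and deterministic polynomial time algorithms have recently reached the factors $(1+\epsilon)^n$ [DJ26] and $e^{o(n)}$ [K+26]. For general complex matrices, approximation is itself #P-hard [AA13].

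Barvinok [Ba16] found a tractable class of complex matrices around the all-ones matrix $J$. If $|a_{ij}-1|\le0.19$, his algorithm achieves relative error $\epsilon$ in $n^{O(\ln n-\ln\epsilon)}$ time. In [Ba17] he proved that the permanent does not vanish when $|a_{ij}-1|\le1/2$, and so replaced $0.19$ by any constant below $1/2$. Whether $1/2$ can be increased was left open. An example of Barvinok and Bukh [Ba17], recalled in Section 4, gives zeros at distance $1/\sqrt2$ from $J$ for all $n\equiv2\pmod4$. Etingof [Et19] obtained other zero-free regions by refining the method of [Ba17], but none contains a larger disc centered at $1$. Recently, Yi [Yi26] gave a deterministic fully polynomial scheme for a class of dense *non-negative* matrices, including those with entries in a fixed positive interval.

Here we obtain polynomial running time for complex matrices and determine the optimal radius. A number $\alpha$ approximates $\operatorname{per}A$ within *relative error* $\epsilon$ if $|\operatorname{per}A-\alpha|<\epsilon|\alpha|$.

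**(1.1) Theorem.** *Fix $0<\gamma<1/\sqrt2$. There are a constant $c=c(\gamma)$ and a deterministic algorithm which, given $0<\epsilon<1$ and an $n\times n$ complex matrix $A$ with $|a_{ij}-1|\le\gamma$ for all $i,j$, approximates $\operatorname{per}A$ within relative error $\epsilon$ in*
$$O\left(n^3\ln(2/\epsilon)+\epsilon^{-c}\right)$$
*arithmetic operations. For entries in $\mathbb Q(i)$, the bit complexity is polynomial in the input size and $1/\epsilon$.*

**(1.2) Theorem.** *Fix $\gamma>1/\sqrt2$. The following problem is #P-hard under polynomial time Turing reductions: given a square matrix $A$ over $\mathbb Q(i)$ with $|a_{ij}-1|\le\gamma$ for all $i,j$, find a rational $p$ with $\frac12|\operatorname{per}A|\le p\le2|\operatorname{per}A|$.*

**(1.3) Theorem.** *For every $\delta<1/\sqrt2$ there is an $N(\delta)$ such that $\operatorname{per}Z\ne0$ for every $n\times n$ complex matrix $Z$ with $n\ge N(\delta)$ and $|z_{ij}-1|\le\delta$ for all $i,j$.*

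We prove Theorem 1.1 in Section 2 and Theorem 1.2 in Section 4. Theorem 1.3 is deduced below.

**(1.4) The idea of the algorithm.** We rescale the rows and columns of $A$ by complex numbers so that all row and column sums become equal, and then expand the permanent around a determinant.

For vectors and matrices we use the normalized Euclidean norms
$$\|x\|^2=\frac1n\sum_i|x_i|^2,\qquad\|B\|^2=\frac1{n^2}\sum_{i,j}|b_{ij}|^2.$$
The usual operator norm satisfies $\|B/n\|_{\rm op}\le\|B\|$. Let $\mathbf 1$ be the all-ones vector and let $\Pi=I-J/n$. A matrix is *centered* if all its row and column sums are $0$. Let $\mathcal B_n(L,\rho)$ be the set of centered $n\times n$ complex matrices $B$ with $\|B\|\le\rho$ and $|b_{ij}|\le L$ for all $i,j$.

The main new ingredient is the following complex version of Sinkhorn scaling, proved in Section 3. For non-negative matrices, the use of scaling to approximate permanents goes back to [L+00].

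**(1.5) Theorem.** *Let $0<\delta<1/\sqrt2$ and put*
$$\rho=\frac{\delta}{\sqrt{1-\delta^2}}<1,\qquad L=\frac4{(1-\rho)^2}.$$
*For every $n\times n$ matrix $A$ with $|a_{ij}-1|<\delta$ for all $i,j$, there are $x,y\in\mathbb C^n$, $\lambda\in\mathbb C$ and $B\in\mathcal B_n(L,\rho)$, depending holomorphically on $A$, such that*
$$x_ia_{ij}y_j=\lambda(1+b_{ij}),\qquad\sum_ix_i=\sum_jy_j=n,$$
$$\frac14\le|\lambda|\le2,\qquad\frac18\le|x_i|,|y_j|\le\frac2{1-\rho}.$$
*If $A$ is symmetric then $x=y$.*

In particular,
$$\operatorname{per}A=\frac{n!\,\lambda^n}{\prod_ix_iy_i}\,F(B),\qquad\text{where}\quad F(B)=\frac{\operatorname{per}(J+B)}{n!}.\tag{1.5.1}$$

**(1.6) Lemma.** *For $L>0$ and $0<\rho<1$ there is a $C$ such that for all $n$ and all $B\in\mathcal B_n(L,\rho)$,*
$$|F(B)-\Delta|\le\frac Cn\quad\text{and}\quad\frac1C\le|\Delta|\le C,\qquad\text{where}\quad\Delta=\det\left(I-\frac{BB^T}{n^2}\right)^{-1/2}.$$
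*The branch of the root is the one equal to $1$ at $B=0$.*

Theorem 1.3 follows from Lemma 1.6 and (1.5.1), with Theorem 1.5 applied to a slightly larger $\delta$.

For real doubly stochastic matrices, the determinantal formula is due to McCullagh [Mc14]. To obtain arbitrary accuracy, we follow the plan of Yi [Yi26]: write matching sums as Gaussian moments, absorb the quadratic term into the Gaussian, and keep only the terms with few variables, using the smallest possible cutoff. Yi's truncation theorem is stated for real matrices. In Section 2 we prove the complex version that we need, together with Lemma 1.6.

The restriction on $n$ in Theorem 1.3 cannot be dropped. Nevertheless, the theorem shows that $1/2$ can be increased for all $n$ simultaneously. Let $\delta_n$ be the minimum of $\max_{i,j}|z_{ij}-1|$ over the $n\times n$ matrices $Z$ with $\operatorname{per}Z=0$.

**(1.7) Corollary.** *We have $\liminf_n\delta_n=1/\sqrt2$ and $1/2<\inf_n\delta_n<0.685$.*

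*Proof.* The first claim follows from Theorem 1.3 and the Barvinok–Bukh example. Thus $\delta_n>0.7$ for all but finitely many $n$. Since $\delta_n>1/2$ for each $n$ by [Ba17], the infimum exceeds $1/2$.

The $3\times3$ matrix with $t$ on the diagonal and $1$ elsewhere has permanent $t^3+3t+2$, which has a root $t\approx0.2980+1.8073i$. Multiply this matrix by $(1+|t|/t)/(1+|t|)$. Every entry is then at distance $|t-1|/(1+|t|)\approx0.6847$ from $1$. ∎

Complex zeros of permanents are also the subject of the report [KW16], and we claim no priority for this small example.

**(1.8) Questions.** What is $\inf_n\delta_n$? Our proof gives no explicit number between $1/2$ and this infimum. What is the complexity of approximation at $\gamma=1/\sqrt2$?

**(1.9) Ramifications.** Section 5 extends Theorems 1.1 and 1.3 to hafnians, with the same constant $1/\sqrt2$.

## 2. The algorithm

In this section, constants depend only on $L$ and $\rho$, or on $\gamma$. The value of $C$ may change from line to line.

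**(2.1) An expansion of $F(B)$.** Let $B\in\mathcal B_n(L,\rho)$, where $\rho<1$. The symmetric $2n\times2n$ matrix
$$M=\frac1n\begin{pmatrix}0&B\\B^T&0\end{pmatrix}$$
satisfies
$$M\mathbf 1=0,\qquad|M_{ij}|\le L/n,\qquad\|M\|_{\rm op}\le\rho.\tag{2.1.1}$$

For any symmetric $2n\times2n$ matrix $R$, define a linear functional $\langle\cdot\rangle_R$ on polynomials in $\xi_1,\dots,\xi_{2n}$ by Wick's rule. That is, $\langle1\rangle_R=1$, monomials of odd degree are sent to $0$, and $\langle\xi_{i_1}\cdots\xi_{i_{2k}}\rangle_R$ is the sum of $\prod_{\{a,b\}}R_{i_ai_b}$ over the $(2k-1)!!$ partitions of $\{1,\dots,2k\}$ into pairs $\{a,b\}$. We have
$$\langle\xi_if\rangle_R=\sum_jR_{ij}\left\langle\partial f/\partial\xi_j\right\rangle_R.\tag{2.1.2}$$
If $R=VV^T$ for a complex matrix $V$ and $\zeta$ is a standard real Gaussian vector, then $\langle f\rangle_R=\mathbf E\,f(V\zeta)$.

Let $e_k$ be the $k$-th elementary symmetric polynomial and let $p_d=\sum_i\xi_i^d$. The number $\mu_k=\langle e_{2k}\rangle_M$ is the total weight of the matchings with $k$ edges, the edge weights being $M_{ij}$. Expanding $\operatorname{per}(J+B)$ according to the entries taken from $B$, we get
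$$F(B)=\sum_{k=0}^n\omega_k\mu_k,\qquad\omega_k=\frac{n^k(n-k)!}{n!}=\prod_{i=0}^{k-1}\left(1-\frac in\right)^{-1}.\tag{2.1.3}$$

Let $h_q$ be the coefficient of $w^{2q}$ in
$$\prod_{i=1}^{2n}\exp\left(\sum_{d\ge3}\frac{(-1)^{d-1}}d\,w^{d-2}\xi_i^d\right).\tag{2.1.4}$$
Thus $h_0=1$ and, for $q\ge1$,
$$h_q=\sum_{j=1}^{2q}\frac1{j!}\sum_{\substack{d_1,\dots,d_j\ge3\\d_1+\dots+d_j=2q+2j}}\ \prod_{a=1}^j\frac{(-1)^{d_a-1}p_{d_a}}{d_a}.\tag{2.1.5}$$
Every monomial of $h_q$ involves at most $2q$ variables and has degree between $2q$ and $6q$. Let $g_{q,k}$ be the value of $\langle\cdot\rangle_M$ on the part of degree $2k$ of $e^{-p_2/2}h_q$.

As formal series, $\prod_i(1+\xi_i)=\exp(p_1-p_2/2+p_3/3-\dots)$. By (2.1.2) and $M\mathbf 1=0$, the functional $\langle\cdot\rangle_M$ vanishes on multiples of $p_1$. Odd powers of $w$ in (2.1.4) carry only monomials of odd degree. Therefore,
$$\mu_k=\sum_{q=0}^kg_{q,k}.\tag{2.1.6}$$

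Next, we claim that
$$\sum_{k\ge0}g_{q,k}z^k=D(z)\,\langle h_q\rangle_{R(z)},\tag{2.1.7}$$
where
$$D(z)=\det(I+zM)^{-1/2}=\exp\left(\sum_{j\ge1}\frac{(-z)^j\operatorname{tr}M^j}{2j}\right),\qquad R(z)=zM(I+zM)^{-1}.$$
Indeed, suppose first that $M$ is any real positive definite matrix and $z>0$ is small. The left side is then the expectation of $e^{-p_2/2}h_q$ under the Gaussian measure with covariance $zM$. Multiplying the density of this measure by $e^{-p_2/2}$ gives $D(z)$ times the Gaussian density with covariance $R(z)$, which proves (2.1.7) in this case. The coefficients of $z^k$ on both sides are polynomials in the entries of $M$, so the identity holds for all complex symmetric $M$.

Our approximation to $F(B)$ is
$$F_{m,s}(B)=\sum_{k=0}^m\sum_{q=0}^{s-1}\omega_kg_{q,k}.$$

**(2.2) Lemma.** *For $L>0$ and $0<\rho<1$ there are $C,K\ge1$ and $0<\eta,\theta<1$ with $K\eta\le1/(2e)$ such that*
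$$|F(B)-F_{m,s}(B)|\le C\left(\theta^m+\left(\frac{Ks}n\right)^s\right)$$
*for all $B\in\mathcal B_n(L,\rho)$ and all integers $1\le s\le m\le\eta n$.*

We describe the algorithm first and prove the lemma afterwards.

**(2.3) The algorithm: proof of Theorem 1.1.** Fix $\gamma<\delta<1/\sqrt2$ and take $L,\rho$ from Theorem 1.5. We apply Lemmas 1.6 and 2.2 to the larger class
$$\mathcal B'=\mathcal B_n\bigl(L+1,(1+\rho)/2\bigr).$$
By Lemma 1.6, there is a constant $N$ such that, for $n\ge N$, the function $|F|$ is bounded above and below on $\mathcal B'$ by positive constants.

Put $\epsilon'=\epsilon/C_0$ for a sufficiently large constant $C_0$. Let $m=O(\ln(2/\epsilon))$ be the least integer with $\theta^m\le\epsilon'$ and $2^{-m}\le\epsilon'$. If $n<N$ or $m>\eta n$, we compute $\operatorname{per}A$ exactly by Ryser's formula, in $2^{O(n)}=2^{O(m)}$ operations. Otherwise we proceed in two steps.

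*Step 1: scaling.* Let $x(z)=\sum_kx^{(k)}z^k$ and $y(z)=\sum_ky^{(k)}z^k$ be the vectors of Theorem 1.5 for the matrix $J+z(A-J)$. They are holomorphic, with bounded coordinates, for $|z|<\delta/\gamma$. Hence the coordinates of $x^{(k)}$ and $y^{(k)}$ are $O((\gamma/\delta)^k)$.

Let $W=(A-J)/n$ and let $\circ$ denote the coordinatewise product. The row sums give $x+z\,x\circ Wy=\lambda\mathbf 1$, and the column sums give a similar equation. Applying $\Pi$, we obtain $x^{(0)}=y^{(0)}=\mathbf 1$ and
$$x^{(k)}=-\Pi\sum_{a+b=k-1}x^{(a)}\circ Wy^{(b)},\qquad y^{(k)}=-\Pi\sum_{a+b=k-1}y^{(a)}\circ W^Tx^{(b)}.$$
Summing $O(\ln(n/\epsilon'))=O(n)$ terms, we find $x(1)$ and $y(1)$ within $\epsilon'/n$ in each coordinate, using $O(n^3)$ operations.

By the bounds of Theorem 1.5, this determines $\lambda=n^{-2}\sum x_ia_{ij}y_j$ and the entries of $B$ within $O(\epsilon'/n)$. It determines the factor in front of $F(B)$ in (1.5.1) within relative error $O(\epsilon')$.

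We multiply the approximation to $B$ by $\Pi$ on both sides. This produces a centered matrix $\widehat B$ and at most quadruples the entrywise error. The matrix $B+t(\widehat B-B)$ lies in $\mathcal B'$ for all $t$ in a disc of radius $\Omega(1/\epsilon')$ about $0$. So $\widehat B\in\mathcal B'$, and since $F$ is bounded on $\mathcal B'$, the Schwarz lemma gives $F(\widehat B)-F(B)=O(\epsilon')$.

*Step 2: computing $F_{m,s}(\widehat B)$.* Let $s$ be the least positive integer with $(Ks/n)^s\le\epsilon'$. Since $Km/n\le1/2$, we have $s\le m$. By Lemma 2.2, $F_{m,s}(\widehat B)$ is within $O(\epsilon')$ of $F(\widehat B)$.

Put $\ell=s-1$. We claim that only $2^{O(m)}$ monomials involve at most $2\ell$ variables and have degree at most $6\ell$. This is clear if $\ell=0$. If $\ell\ge1$, the minimality of $s$ gives
$$(n/\ell)^\ell<K^\ell/\epsilon'\le(2K)^m.$$
So there are at most $(en/\ell)^{2\ell}=2^{O(m)}$ sets of $2\ell$ variables, and each supports at most $2^{8\ell}$ such monomials.

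We compute $M,\dots,M^m$ for $\widehat B$ in $O(n^3m)$ operations. This gives $D(z)$ and $R(z)$ modulo $z^{m+1}$. Using (2.1.2), we evaluate $\langle\cdot\rangle_{R(z)}$ modulo $z^{m+1}$ on the monomials just counted, in order of increasing degree. Each takes $m^{O(1)}$ operations, as does finding its coefficients in $h_0,\dots,h_\ell$ from the product (2.1.4). Now (2.1.7) yields all the required $g_{q,k}$, and hence $F_{m,s}(\widehat B)$.

Substituting the results of both steps into (1.5.1), we obtain $\operatorname{per}A$ within relative error $O(\epsilon')$, which is below $\epsilon$ if $C_0$ is large. The number of operations is $O(n^3m)+2^{O(m)}$, as claimed.

For input over $\mathbb Q(i)$, we use exact arithmetic. The recursions of the two steps evaluate polynomials of degree $O(\ln(2n/\epsilon))$ in the entries of $A$ and $\widehat B$ respectively, whose rational coefficients have numerators and a common denominator of polynomial bit size. The remaining operations are sums and products of polynomially many such numbers, and their quotients. So all numbers have polynomial bit size. ∎

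**(2.4) Proof of Lemma 2.2.** Fix $\rho<r<1$. We treat small and large $k$ separately.

*Small $k$.* By (2.1.1), the squared moduli of the entries in a row of $M$ sum to at most $2L^2/n$. Hence
$$|(M^j)_{ab}|\le\frac{2L^2}n\rho^{j-2}\quad\text{for}\quad j\ge2.$$
It follows that for some constant $C_1\ge1$,
$$|\ln D(z)|\le C_1\quad\text{and}\quad|R(z)_{ab}|\le\frac{C_1}n\qquad\text{whenever}\quad|z|\le\frac1r.\tag{2.4.1}$$

The inner sum in (2.1.5) has at most $4^q$ terms. Each is a sum of $(2n)^j$ monomials of degree $2q+2j$, with coefficients at most $1$ in modulus. Each monomial has $(2q+2j-1)!!\le(q+j)^{q+j}\le(3q)^{q+j}$ pairings. Therefore, for $q\ge1$ and $|z|\le1/r$,
$$\left|\langle h_q\rangle_{R(z)}\right|\le4^q\sum_{j=1}^{2q}\frac{(2n)^j}{j!}\left(\frac{3C_1q}n\right)^{q+j}\le\left(\frac{Kq}n\right)^q,\qquad K=\left\lceil12C_1e^{6C_1}\right\rceil.$$
Put $\tau_0=1$ and $\tau_q=(Kq/n)^q$. Cauchy's estimate applied to (2.1.7) gives
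$$|g_{q,k}|\le Cr^k\tau_q.\tag{2.4.2}$$

Choose $\eta>0$ so small that $K\eta\le1/(2e)$ and $\theta=r/(1-\eta)<1$. For $k\le\eta n$ we have $\omega_k\le(1-\eta)^{-k}$. For $q+1\le\eta n$ we have $\tau_{q+1}/\tau_q\le eK(q+1)/n\le1/2$. Consequently,
$$\omega_k\sum_{q=s}^k|g_{q,k}|\le C\theta^k\tau_s\qquad\text{for}\quad0\le s\le k\le\eta n.\tag{2.4.3}$$
Taking $s=0$ and using (2.1.6), we obtain
$$\omega_k|\mu_k|\le C\theta^k\tag{2.4.4}$$
for $k\le\eta n$.

*Large $k$.* We show that (2.4.4) also holds for $\eta n<k\le n$. We use a known bound on elementary symmetric polynomials of vectors with zero sum, see [HN24], and include its proof.

Let $X\in\mathbb C^{2n}$ satisfy $\sum_iX_i=0$, and put $T=\frac12\sum_i|X_i|^2$. The mean of the numbers $|1+tX_i|^2$ is $1+|t|^2T/n$, so the arithmetic-geometric mean inequality gives
$$\prod_i|1+tX_i|\le\left(1+|t|^2T/n\right)^n.$$
By Cauchy's estimate,
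$$|e_{2k}(X)|\le\left(\frac Tn\right)^k\inf_{u>0}\frac{(1+u)^n}{u^k}=\left(\frac Tn\right)^k\frac{n^n}{k^k(n-k)^{n-k}}\le(n+1)\binom nk\left(\frac Tn\right)^k.$$
Hence
$$\omega_k|e_{2k}(X)|\le(n+1)\frac{T^k}{k!}\le(n+1)r^ke^{T/r}.$$

Take the Takagi factorization $M=U\Sigma U^T$, where $U$ is unitary and $\Sigma$ is the diagonal matrix of the singular values $\sigma_i\le\rho$. Let $X=U\Sigma^{1/2}\zeta$ with $\zeta$ standard real Gaussian. Then $\mu_k=\mathbf E\,e_{2k}(X)$ and $T=\frac12\sum_i\sigma_i\zeta_i^2$. Also $M\mathbf 1=0$ implies $\Sigma^{1/2}U^T\mathbf 1=0$, so $\sum_iX_i=0$.

By (2.1.1), $\sum_i\sigma_i^2\le4L^2$, and hence $\sum_i\sigma_i\le2L\sqrt{2n}$. Thus
$$\omega_k|\mu_k|\le(n+1)r^k\prod_i\left(1-\frac{\sigma_i}r\right)^{-1/2}\le r^ke^{C\sqrt n}.$$
For $k>\eta n$ we have $r^k\le\theta^k(1-\eta)^{\eta n}$, and (2.4.4) follows.

To finish the proof, we sum (2.4.3) over $s\le k\le m$ and (2.4.4) over $k>m$. ∎

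**(2.5) Proof of Lemma 1.6.** Since $\det(I+zM)=\det(I-z^2BB^T/n^2)$, we have $\Delta=D(1)$. The bounds on $|\Delta|$ follow from (2.4.1).

As $|F(B)|\le(1+L)^n$, we may assume that $n\ge1/\eta$. Apply Lemma 2.2 with $s=1$ and $m=\lfloor\eta n\rfloor$ to get $F(B)-F_{m,1}(B)=O(1/n)$. We have $D(1)=\sum_kg_{0,k}$ and $0\le1-1/\omega_k\le k^2/n$. By (2.4.2),
$$|F_{m,1}(B)-D(1)|\le C\sum_{k\le m}\frac{k^2}n\theta^k+C\sum_{k>m}r^k=O(1/n).\qquad∎$$

## 3. Proof of Theorem 1.5

Let $\mathcal U$ be the open polydisc of matrices $A$ with $|a_{ij}-1|<\delta$ for all $i,j$. Let $H\subset\mathbb C^n$ be the subspace of vectors with zero sum. For $(A,u,v)\in\mathcal U\times H\times H$, put
$$x=\mathbf 1+u,\qquad y=\mathbf 1+v,\qquad Q=(x_ia_{ij}y_j),$$
$$\Phi(A,u,v)=\left(\Pi Q\mathbf 1,\ \Pi Q^T\mathbf 1\right)\in H\times H.$$
Thus $\Phi=0$ if and only if $Q=\lambda J+S$ for some $\lambda\in\mathbb C$ and some centered $S$. Define
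$$\mathcal S=\bigl\{(A,u,v):\ \Phi(A,u,v)=0,\ \|u\|<1,\ \|v\|<1\bigr\}.$$
We first show that the solutions in $\mathcal S$ stay away from the boundary $\|u\|=1$ or $\|v\|=1$, and then that they are non-degenerate.

**(3.1) Lemma.** *Let $(A,u,v)\in\mathcal S$. Then $\|u\|,\|v\|\le\rho$, the numbers $\lambda,x_i,y_j$ satisfy the bounds of Theorem 1.5, and $B=S/\lambda$ belongs to $\mathcal B_n(L,\rho)$.*

*Proof.* Put $\alpha=\|u\|^2$, $\beta=\|v\|^2$ and $\kappa=1-2\delta^2>0$. The entries of $Q-xy^T$ are $x_i(a_{ij}-1)y_j$, so
$$\|Q-xy^T\|^2\le\delta^2\|x\|^2\|y\|^2=\delta^2(1+\alpha)(1+\beta).\tag{3.1.1}$$
On the other hand,
$$Q-xy^T=(\lambda-1)J-u\mathbf 1^T-\mathbf 1v^T+(S-uv^T),$$
and the four summands are pairwise orthogonal. The middle two have squared norms $\alpha$ and $\beta$. Subtracting these from (3.1.1), we get
$$|\lambda-1|^2+\|S-uv^T\|^2\le\frac{(1-\alpha)(1-\beta)-\kappa(1+\alpha)(1+\beta)}2.\tag{3.1.2}$$

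The right side is at most $(1-\kappa)/2=\delta^2$, so $|\lambda-1|\le\delta$. It is also non-negative. Since $\alpha,\beta<1$, this gives $1-\alpha\ge\kappa(1+\alpha)$, that is,
$$\alpha\le\frac{1-\kappa}{1+\kappa}=\rho^2.$$
Similarly, $\beta\le\rho^2$.

By (3.1.2) and the Cauchy–Schwarz inequality,
$$|\lambda-1|+\|S-uv^T\|<\sqrt{(1-\alpha)(1-\beta)}\le1-\sqrt{\alpha\beta}.$$
As $\|uv^T\|=\sqrt{\alpha\beta}$, we obtain $\|S\|<1-|\lambda-1|\le|\lambda|$. Hence $\|B\|<1$.

We now sharpen this bound. The matrix $(J+B)/n$ fixes $\mathbf 1$ and acts on the invariant subspace $H$ as $B/n$, so its operator norm is $1$. For the Hermitian inner product associated with $\|\cdot\|$, this gives
$$|\langle Q,xy^T\rangle|\le|\lambda|\,\|x\|\,\|y\|.$$
By (3.1.1), the distance from $xy^T$ to the line $\mathbb CQ$ is at most $\delta\|x\|\|y\|$. Therefore,
$$|\langle Q,xy^T\rangle|^2\ge(1-\delta^2)\|Q\|^2\|x\|^2\|y\|^2.$$
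Since $\|Q\|^2=|\lambda|^2(1+\|B\|^2)$, the last two inequalities yield $(1-\delta^2)(1+\|B\|^2)\le1$. This says that $\|B\|\le\rho$.

It remains to bound the entries. The $i$-th row of $Q$ sums to $n\lambda\ne0$, so $x_i\ne0$ and
$$\left|\frac\lambda{x_i}-1\right|=\left|\frac1n\sum_j(a_{ij}-1)y_j\right|\le\delta\|y\|\le\delta\sqrt{1+\rho^2}=\rho.$$
The same holds for $\lambda/y_j$. Together with $|\lambda-1|\le\delta$, this gives the stated bounds on $\lambda,x_i,y_j$. Finally,
$$|1+b_{ij}|=\frac{|\lambda|\,|a_{ij}|}{|\lambda/x_i|\,|\lambda/y_j|}\le\frac{(1+\delta)^2}{(1-\rho)^2}\le\frac3{(1-\rho)^2},$$
and so $|b_{ij}|\le L$. ∎

**(3.2) Lemma.** *At every point of $\mathcal S$, the differential of $\Phi$ with respect to $(u,v)$ is invertible.*

*Proof.* Let $(\dot u,\dot v)\in H\times H$ lie in the kernel. Since the $x_i$ and $y_j$ are non-zero, we may write $\dot u_i=x_if_i$ and $\dot v_j=y_jg_j$. The corresponding variation of $Q$ has entries $\lambda(1+b_{ij})(f_i+g_j)$. As $B$ is centered, the vanishing of the differential means that
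$$\Pi f+\frac Bn\Pi g=0\quad\text{and}\quad\Pi g+\frac{B^T}n\Pi f=0.$$
Since $\|B/n\|_{\rm op}<1$, we get $\Pi f=\Pi g=0$. Thus $\dot u$ is a multiple of $x$ and $\dot v$ is a multiple of $y$. But $x,y\notin H$, so $\dot u=\dot v=0$. ∎

**(3.3) Proof of Theorem 1.5.** By Lemma 3.2 and the implicit function theorem, $\mathcal S$ is a complex manifold and the projection $\mathcal S\to\mathcal U$ is locally biholomorphic. By Lemma 3.1, $\mathcal S$ is the zero set of $\Phi$ in $\mathcal U\times\{\|u\|\le\rho,\ \|v\|\le\rho\}$, so the projection is proper. As $\mathcal U$ is connected, the projection is a covering with a constant finite number of sheets.

For $A=J$ we have $\Phi=(nu,nv)$, so the fiber over $J$ is the single point $u=v=0$. Hence every $A\in\mathcal U$ has exactly one preimage in $\mathcal S$, and this preimage depends holomorphically on $A$. Lemma 3.1 supplies the required bounds.

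If $A$ is symmetric and $(A,u,v)\in\mathcal S$, then also $(A,v,u)\in\mathcal S$. By uniqueness, $x=y$. ∎

## 4. Proof of Theorem 1.2

Near a zero of the permanent, approximate values suffice to locate the zero exactly. This idea is used in [AA13] for unrestricted matrices. We apply it near the Barvinok–Bukh matrix, and then pass to an arbitrary 0-1 matrix by interpolation along a line, as in the standard worst-case to average-case reductions.

We write $X'$ for the matrix $X$ with its first row and column deleted. In this section, $i=\sqrt{-1}$.

**(4.1) The Barvinok–Bukh matrix.** Let $n=2\ell$ with $\ell$ odd. Put $s_j=1$ for $j\le\ell$ and $s_j=-1$ for $j>\ell$, and define $Z$ by
$$z_{jk}=\frac{1+is_js_k}2.$$
Every entry is at distance $1/\sqrt2$ from both $0$ and $1$.

If a square matrix consists of $a$ copies of a row $u$ and $b$ copies of a row $v$, its permanent is $a!\,b!$ times the coefficient of $t^a$ in $\prod_k(u_kt+v_k)$. For $Z$ and $Z'$ these products are
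$$2^{-\ell}(1+t^2)^\ell\quad\text{and}\quad2^{-\ell}(1+t^2)^{\ell-1}\bigl((1-i)t+1+i\bigr),$$
with $a=\ell$ and $a=\ell-1$ respectively. Since $\ell$ is odd,
$$\operatorname{per}Z=0\quad\text{and}\quad|\operatorname{per}Z'|\ge2^{-n}.\tag{4.1.1}$$

**(4.2) Lemma.** *Fix $\gamma>1/\sqrt2$. Let $Y$ be an $n\times n$ 0-1 matrix with $n\equiv2\pmod4$ and $\operatorname{per}Y'\ne0$. With an oracle for the problem of Theorem 1.2, one can compute $\operatorname{per}Y/\operatorname{per}Y'$ in polynomial time.*

*Proof.* Fix a rational $0<h_0<1$ with $1/\sqrt2+5h_0\le\gamma$. Put
$$X(t)=Z+t(Y-Z),\qquad\phi(t)=\frac{\operatorname{per}X(t)}{\operatorname{per}X(t)'},\qquad t_0=\frac{h_0}{2^{n+1}\,n\cdot n!}.$$
For $0\le t\le t_0$, the entries of $X(t)$ have modulus at most $1$ and differ from those of $Z$ by at most $t$. So both permanents differ from their values at $t=0$ by at most $n\cdot n!\,t$. By (4.1.1), $|\operatorname{per}X(t)'|\ge2^{-n-1}$ and $|\phi(t)|\le h_0$.

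Fix a rational $t\in[0,t_0]$ of polynomial bit size. Subtracting $w$ from the $(1,1)$ entry of $X(t)$ gives a matrix with permanent
$$(\phi(t)-w)\operatorname{per}X(t)'.$$
Suppose that we know $c\in\mathbb Q(i)$ and $h\le h_0$ with $|\phi(t)-c|\le h$. Initially, $c=0$ and $h=h_0$. We query the oracle at the points
$$w=c+\frac{h(a+bi)}8,\qquad a,b\in\{-8,\dots,8\}.$$
These queries are legitimate, since $|w|\le4h_0$ and $t\le h_0$. One of the points is within $h/8$ of $\phi(t)$. Therefore the point with the smallest answer is within $h/2$ of $\phi(t)$. We take that point as the new $c$ and halve $h$.

Let $d$ be a common denominator of the entries of $X(t)$. The real and imaginary parts of $\phi(t)$ are fractions with denominators at most $(n!\,d^n)^2$. After polynomially many halvings, we recover them exactly by continued fractions.

In this way we compute $\phi(t_j)$ at $t_j=jt_0/(2n+1)$ for $j=1,\dots,2n+1$. By linear algebra, we find polynomials $f,g$ of degree at most $n$, not both zero, with $f(t_j)=\phi(t_j)g(t_j)$ for all $j$. The polynomial
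$$f(t)\operatorname{per}X(t)'-g(t)\operatorname{per}X(t)$$
has degree at most $2n$ and at least $2n+1$ roots, so it vanishes. Thus $g\ne0$ and $\phi=f/g$ as rational functions. Since $\operatorname{per}Y'\ne0$, cancelling common factors and substituting $t=1$ gives $\operatorname{per}Y/\operatorname{per}Y'$. ∎

**(4.3) Proof of Theorem 1.2.** By [Va79], it suffices to compute the permanent of a given $k\times k$ 0-1 matrix $T$. A bipartite matching algorithm either shows that $\operatorname{per}T=0$ or permutes the columns so that the diagonal consists of 1s.

In the second case, let $T_j$ be the principal submatrix on the indices $j,\dots,k$, and put $\operatorname{per}T_{k+1}=1$. All the numbers $\operatorname{per}T_j$ are positive. We apply Lemma 4.2 to $T_j\oplus I$, where the identity block has size at most $3$ and makes the total size $2$ modulo $4$. This gives $\operatorname{per}T_j/\operatorname{per}T_{j+1}$. The product of these ratios is $\operatorname{per}T$. ∎

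## 5. Ramifications

**(5.1) Hafnians.** For a symmetric $2n\times2n$ matrix $A$, the *hafnian* $\operatorname{haf}A$ is the sum of $\prod_{\{i,j\}}a_{ij}$ over all perfect matchings of $\{1,\dots,2n\}$. The results of [Ba17] and [Yi26] quoted in Section 1 also cover hafnians, with the same radius $1/2$ in the complex case.

**(5.2) Theorem.** *Theorems 1.1 and 1.3 hold for hafnians of symmetric $2n\times2n$ complex matrices.*

*Proof.* The diagonal does not affect the hafnian, so we fill it with 1s. Theorem 1.5 gives $x=y$ and a symmetric $B\in\mathcal B_{2n}(L,\rho)$ with
$$\operatorname{haf}A=\frac{\lambda^n}{\prod_ix_i}\operatorname{haf}(J+B).$$
The matrix $M=B/(2n)$ satisfies (2.1.1). In place of (2.1.3), we have
$$\frac{\operatorname{haf}(J+B)}{(2n-1)!!}=\sum_{k=0}^n\omega_k'\mu_k,\qquad\omega_k'=\prod_{i=0}^{k-1}\left(1-\frac{2i+1}{2n}\right)^{-1}.$$

The estimates of $g_{q,k}$ and $\mu_k$ in Section 2 use only (2.1.1) and the symmetry of $M$. The new weights again satisfy $0\le1-1/\omega_k'\le k^2/n$, and $\omega_k'\le(1-\eta)^{-k}$ for $k\le\eta n$. Moreover, for $1\le k\le n$,
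$$\frac{\omega_k'}{\omega_k}=\prod_{i=0}^{k-1}\frac{n-i}{n-i-1/2}\le\frac n{n-k+1/2}\le2n.$$
In the estimate for large $k$, this factor is absorbed by $e^{C\sqrt n}$. Hence Lemmas 2.2 and 1.6 hold for the normalized hafnian of symmetric $B$, with $\Delta=\det(I+B/(2n))^{-1/2}$. This proves the analogue of Theorem 1.3.

The algorithm of Section 2.3 applies with the new weights, since Step 1 preserves symmetry. In place of Ryser's formula, we compute the hafnians of all principal submatrices by row expansion, in $2^{O(n)}$ operations. ∎

**(5.3) Sharpness for hafnians.** The zero-free radius cannot exceed $1/\sqrt2$ here either. Let $s\in\{-1,1\}^{2n}$ have zero sum, and let $t=-e^{2i\varphi}$. Wick's rule and Laplace's integral for the Legendre polynomial $P_n$ give
$$\operatorname{haf}(J+tss^T)=\mathbf E\,(\zeta_1^2-t\zeta_2^2)^n=2^nn!\,e^{in\varphi}P_n(\cos\varphi).$$
The functions $P_n(\cos\varphi)$ have zeros $\varphi_n\to\pi/4$. For these values, $(J+tss^T)/2$ has zero hafnian, and the distances of its entries from $1$ tend to $1/\sqrt2$.
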